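\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\bs}{\boldsymbol}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\ba}{\mathbf a}
\newcommand{\bd}{\mathbf d}
\newcommand{\tc}{\tilde\chi}
\newcommand{\p}{\partial}

\title[Quantized blow-up manifolds for wave maps]{Blow-up manifolds for the quantized dynamics of energy-critical corotational wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
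We consider 1-corotational wave maps from $\mathbb R^{1+2}$ into the 2-sphere. For each integer $\ell\ge2$, Jeong \cite{Jeong} found smooth solutions concentrating at the rate $(T-t)^\ell|\log(T-t)|^{-\ell/(\ell-1)}$, and predicted that their data form a smooth manifold. We prove that the set of \emph{all} smooth degree one data with this rate is an immersed $C^\infty$ submanifold of codimension exactly $\ell-1$. No bound on the energy and no closeness of the data to a profile is assumed. Each point of this manifold is a limit of data from every lower regime, including the stable regime of Rapha\"el and Rodnianski. The proof combines a regularity theorem for solutions that are only uniformly close to a bubble with a degree argument for the complexified equation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Wave map problem}
A 1-corotational map $(\sin u\cos\theta,\sin u\sin\theta,\cos u)$ from $\mathbb R^{1+2}$ to $\mathbb S^2$ is a wave map when $u=u(t,r)$ solves
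\begin{equation}\label{wm}
\p_t^2u-\p_r^2u-\frac1r\p_ru+\frac{\sin 2u}{2r^2}=0 .
\end{equation}
We write $\bs u=(u,\p_tu)$. The equation and the energy norm
\[
\|(u,\dot u)\|_{\mathcal H}^2=\int_0^\infty\Big(|\p_ru|^2+\frac{|u|^2}{r^2}+|\dot u|^2\Big)r\,dr
\]
are invariant under the same scaling. The harmonic map is $Q(r)=2\arctan r$, and we set $Q_\lambda=Q(\cdot/\lambda)$, $\bs Q_\lambda=(Q_\lambda,0)$.

A smooth solution can become singular only at $r=0$, and only by bubbling \cite{Struwe}. The soliton resolution theorem (\cite{DKMM}, \cite[Theorem 1]{JL}) says the following. If a finite energy solution with $u(t,0)=0$ blows up at $T<\infty$, then as $t\to T$,
\begin{equation}\label{resolution}
\Big\|\bs u(t)-\sum_{j=1}^J\iota_j\bs Q_{\lambda_j(t)}-\bs u^*\Big\|_{\mathcal H}\to0,\qquad \lambda_1\ll\dots\ll\lambda_J\ll T-t,
\end{equation}
where $\iota_j=\pm1$ and $\bs u^*$ is a fixed finite energy pair with $u^*(0)=0$.

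\subsection{Blow-up near $Q$}
For data of limited regularity, a single bubble can concentrate at a continuum of rates \cite{KST,JLR}. The known rates for smooth data are described by the functions
\[
\mu_1(t)=2e^{-1}t\,e^{-\sqrt{|\log t|}},\qquad \mu_\ell(t)=\frac{t^\ell}{|\log t|^{\ell/(\ell-1)}}\quad(\ell\ge2).
\]
Let $\cX$ be the affine Fr\'echet space of real pairs $\bs u_0\in\bs Q+\mathcal H$ that extend to smooth odd functions of $r$, with the topology of $\mathcal H\cap C^\infty_{\rm loc}$. Let $\cM_\ell\subset\cX$ be the set of all data whose solution blows up at some $T<\infty$ and satisfies
\begin{equation}\label{defM}
\bs u(t)-\bs Q_{c\mu_\ell(T-t)}\ \text{ converges in $\mathcal H$ as }t\to T
\end{equation}
for some $c>0$, with $c=1$ if $\ell=1$. By \eqref{resolution}, and since $\mathcal H$ controls the uniform norm, \eqref{defM} is equivalent to
\begin{equation}\label{unif}
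\sup_{r\le T-t}\big|u(t,r)-Q_{c\mu_\ell(T-t)}(r)\big|\to0\quad\text{as }t\to T .
\end{equation}

Rapha\"el and Rodnianski \cite{RR} constructed an open set of blow-up data, and K.~Kim \cite{Kim} showed that its smooth elements lie in $\cM_1$. Adapting the work of Rapha\"el and Schweyer \cite{RS} on the heat flow, Jeong obtained the excited regimes.

\begin{theorem}[Quantized blow-up \cite{Jeong}]\label{thm:J}
For each $\ell\ge2$, the set $\cM_\ell$ contains data arbitrarily close to $\bs Q$ in $\mathcal H$.
\end{theorem}

Analogous constructions now exist for Schr\"odinger maps \cite{JXYZ} and for the energy-critical Schr\"odinger equation \cite{TKim}.

\subsection{Main theorem}
Theorem \ref{thm:J} is proved by selecting $\ell-1$ parameters in a well-prepared family with Brouwer's theorem. This gives neither uniqueness nor continuity of the parameters, and it says nothing about other elements of $\cM_\ell$. The existence of a smooth manifold is stated as an expectation in \cite{Jeong}, in the remark on instability. We prove it for the whole set $\cM_\ell$. A function on $\cX$ is called smooth if, for every $k$, it is locally $C^k$ with respect to some seminorm $C^N([0,N])$.

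\begin{theorem}[Blow-up manifolds]\label{thm:main}
For every $\ell\ge1$, the set $\cM_\ell$ is an injectively immersed $C^\infty$ submanifold of $\cX$ of codimension $\ell-1$. More precisely:
\begin{enumerate}
\item[(i)] Every $\bs u_0\in\cM_\ell$ has a neighborhood $\mathcal U$ in $\cX$ and a smooth submersion $\Gamma:\mathcal U\to\mathbb R^{\ell-1}$ with $\bs u_0\in\Gamma^{-1}(0)\subset\cM_\ell$. The functions $T$ and $c$ are smooth on the \emph{leaf} $\Gamma^{-1}(0)$. In particular, $\cM_1$ is open.
\item[(ii)] Two leaves coincide near any common point, and countably many leaves cover $\cM_\ell$.
\item[(iii)] If $\ell\ge2$, every solution with data in $\cM_\ell$ satisfies
\[
\frac2{\p_ru(t,0)}=c\,\mu_\ell(T-t)\Big(1+O\Big(\frac{\log|\log(T-t)|}{|\log(T-t)|}\Big)\Big).
\]
\end{enumerate}
\end{theorem}

The second result describes how these manifolds are attached to each other.

\begin{theorem}[Instability]\label{thm:adj}
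If $1\le k<\ell$, then $\cM_\ell\subset\overline{\cM_k}$.
\end{theorem}

\begin{corollary}\label{cor}
The set $\bigcup_{\ell\ge2}\cM_\ell$ lies in the boundary of the open set $\cM_1$, so it is nowhere dense. For every $\ell$, the real-analytic data
\[
\big(Q+rp_0(r^2)e^{-r^2},\ rp_1(r^2)e^{-r^2}\big),\qquad p_0,p_1\text{ polynomials},
\]
that belong to $\cM_\ell$ are dense in $\cM_\ell$. In particular, every quantized rate occurs for real-analytic data.
\end{corollary}

\begin{remark}[Codimension]
By (ii) and Baire's theorem, $\cM_\ell$ contains no submanifold of codimension less than $\ell-1$. Thus the parameter count of \cite{Jeong} is optimal. We use Theorem \ref{thm:J} only to know that $\cM_\ell$ is nonempty.
\end{remark}

\begin{remark}[Other blow-up manifolds]
The closest results are the Lipschitz manifolds of Collot \cite{Collot} for the supercritical wave equation and of Kim and Kwon \cite{KK} for the Chern--Simons--Schr\"odinger equation. They are obtained by estimating differences of solutions in a bootstrap regime. Here the only hypothesis is \eqref{unif}, and no difference estimate is needed.
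\end{remark}

\begin{remark}[Limitations]
We do not prove that $\cM_\ell$ is embedded: a nearby solution might avoid collapse near time $T$ and blow up later with the same rate. We also do not describe all solutions near $\cM_\ell$, nor perturbations outside the corotational class.
\end{remark}

\subsection{Notation}
From Section 2 on, $t>0$ is the time \emph{remaining} until $T$. Solutions evolve towards $t=0$, and the past of a point of the cone $\{r\le t\}$ lies in that cone. We put
\begin{gather*}
\Box=\p_t^2-\p_r^2-r^{-1}\p_r+r^{-2},\qquad L=\log(1/t),\qquad \jy=1+y,\\
S(y)=\sin Q(y)=\frac{2y}{1+y^2},\qquad H=-\p_y^2-\frac1y\p_y+\frac{1-2S^2}{y^2},
\end{gather*}
so that $HS=0$, and $S_\lambda=S(\cdot/\lambda)$. The smooth cut-off $\chi$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. We fix a nonzero $Z\ge0$ in $C_c^\infty((1,2))$ and write $(f,Z)=\int fZ\,dy/y$.

\subsection{Strategy of the proof}
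We first show that a solution uniformly close to a bubble in the cone is smooth on the time scale $t$. We use H\"older norms in time and a compactness argument in the spirit of Simon's proof of the Schauder estimates \cite{Simon}. It follows that $\lambda=2/\p_ru(t,0)$ satisfies
\[
\lambda''\Big(\log\frac\lambda2+\frac12\Big)+\frac{\lambda'^2}{2\lambda}+\int_t\lambda'''(s)\log(s-t)\,ds\approx\text{a smooth function of }t .
\]
Nonlocal laws of this kind appear in the work of Pillai \cite{Pillai} and, for the heat flow, of D\'avila, del Pino and Wei \cite{DPW}. At fixed $T$, our law has $\ell$ unstable modes and one neutral mode.

These estimates also hold for complex solutions. The shooting map of the usual topological argument \cite{CMM,RS,Jeong} is then holomorphic and of degree one, hence biholomorphic. This gives uniqueness and analytic dependence at once. The use of degree one holomorphic maps to build stable manifolds comes from complex dynamics; see \cite{HOV}. Varying $T$ removes one condition.

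\subsection*{Organization of the paper}
Section 2 contains the linear estimates. Section 3 proves regularity and the modulation equations for trapped solutions. Section 4 proves the main results, and Appendix A a Liouville property.

\section{The linearized dynamics}

\subsection{The free propagator}
If $G$ vanishes for large $t$, the solution of $\Box g=r^{-2}G$ that vanishes for large $t$ is given by Poisson's formula for $e^{i\theta}g$:
\begin{gather*}
\cR G(t,r)=\int_0^\infty\!\!\int_0^\infty K(s,r,\rho)\,G(t+s,\rho)\,ds\,\frac{d\rho}\rho,\\
K=\frac1{2\pi}\int_0^{2\pi}e_{d}(s)\cos\theta\,d\theta,\qquad e_d(s)=\frac{\mathbf 1_{s>d}}{\sqrt{s^2-d^2}},\qquad d=|r-\rho e^{i\theta}| .
\end{gather*}
Note that $K=0$ for $s<|r-\rho|$. Given $\mu>0$, set
\[
|f|_*=\frac{|f|}{r+\mu}+|\p_tf| .
\]

\begin{lemma}[Kernel bounds]\label{lem:K}
With $\kappa=\min(r/\rho,\rho/r)$, we have
\begin{equation}\label{K}
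\int_0^\infty|K|\,ds\lesssim\kappa^{1/2},\qquad |K|\lesssim r\rho s^{-3}\quad\text{for }s\ge2(r+\rho).
\end{equation}
If $0<\delta<\frac12$ and $|G|_*\le\langle\rho/\mu\rangle^{-\delta}$ on the past of $(t,r)$, then $|\cR G|_*(t,r)\lesssim_\delta\langle r/\mu\rangle^{-\delta}$.
\end{lemma}

\begin{proof}
For $d<d'$, direct integration gives $\|e_d-e_{d'}\|_{L^1}\le2\operatorname{arccosh}(d'/d)$. Since $\cos\theta$ has mean zero, we may subtract $e_{r+\rho}$ in the definition of $K$. Both bounds in \eqref{K} follow. They give the estimate for $\p_t\cR G=\cR\p_tG$, and for the part $\rho\le2(r+\mu)$ of $\cR G$.

Let $\rho\ge2r$. The primitive $\operatorname{arccosh}\max(s/d,1)$ of $e_d$ is monotone in $d\in[\rho-r,\rho+r]$. Hence $K_1=\int_0^sK$ satisfies $\int_0^{3\rho}|K_1|\,ds\lesssim r$ and $|K_1(3\rho)|\lesssim r/\rho$. Integrating by parts on $s\le3\rho$ gives
\[
\Big|\int Kf\,ds\Big|\lesssim\frac r\rho\sup_{s\ge\rho-r}\big(|f|+\rho|f'|\big).
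\]
So the part $\rho\ge2(r+\mu)$ of $\cR G$ is $O(r\langle r/\mu\rangle^{-\delta})$.
\end{proof}

\subsection{The tail of the resonance}
For $\alpha=\alpha(t)$ vanishing for large $t$, put $\cP\alpha=\cR[2r\alpha]$. Then
\[
\frac{\cP\alpha}r=\int_0^\infty\mathsf k(x)\,\alpha(t+rx)\,dx,\qquad \mathsf k(x)=2x-2\sqrt{(x^2-1)_+}.
\]
Indeed, the free wave $W(s,r)$ on $\mathbb R^2$ with data $(0,\log r)$ has $\Delta W=e_r(s)$. So the solution of $\Box g=0$ with data $(0,2/r)$ is $2\p_rW=\mathsf k(s/r)$. At infinity $\mathsf k=x^{-1}+O(x^{-3})$. Integration by parts gives
\begin{equation}\label{dP}
\p_t\cP\alpha=\cP'\alpha:=-\int_0^\infty\mathsf k'(x)\big(\alpha(t+rx)-\alpha(t)\big)dx .
\end{equation}
We write $\Delta_hf=h^{-1/2}(f(\cdot+h)-f)$ for increments in time.

\begin{lemma}\label{lem:P}
\textup{(i)} If the $C^{1/2}$ seminorm of $\alpha$ on $[t,\infty)$ is at most $1$, then
\[
|\p_t\cP\Delta_h\alpha|\lesssim1,\qquad r^{-1}\cP\Delta_h\alpha=\Delta_h\alpha(t)\log_+(h/r)+O(1).
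\]
\textup{(ii)} If $\alpha$ is $C^1$, then
\[
\frac{\cP\alpha}r=\alpha(t)\Big(\log\frac2r+\frac12\Big)-\int_t^\infty\alpha'(s)\log(s-t)\,ds+O\Big(r\sup_{s\ge t}|\alpha'(s)|\Big).
\]
\end{lemma}

\begin{proof}
(i) Formula \eqref{dP} gives the first bound. It also gives $|\p_t\cP\alpha|\lesssim r^{1/2}$, which settles the case $r\ge h$. For $r\le h$, integrate from $r$ to $h$ the identity
\[
r\p_r(r^{-1}\cP\Delta_h\alpha)=-\int_0^\infty(x\mathsf k)'\,\Delta_h\alpha(t+rx)\,dx=-\Delta_h\alpha(t)+O\big((r/h)^{1/2}\big).
\]
(ii) For $x\ge1$ we have $\int_0^x\mathsf k=x^2-x\sqrt{x^2-1}+\operatorname{arccosh}x$. Hence $\int_0^x\mathsf k-\log2x-\frac12$ is integrable on $(0,\infty)$, and we integrate by parts.
\end{proof}

\subsection{The linearized operator}
\begin{lemma}[Inversion of $H$]\label{lem:H}
Let $0\le a<1<p$ and $\omega=y^a\jy^{p-a}$. For $f$ bounded on $(0,Y]$, uniformly in $Y\ge2$,
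\[
\sup\omega^{-1}|f|\lesssim|(f,Z)|+\sup\omega^{-1}|y^2Hf| .
\]
Moreover $\sup_{y\le2}y^{-1}|f|\lesssim|(f,Z)|+\sup_{y\le2}y^{-3/2}|y^2Hf|$.
\end{lemma}

\begin{proof}
The function $\tilde S=S\int_1^y\frac{d\rho}{\rho S^2}$ satisfies $H\tilde S=0$ and $|\tilde S|\lesssim1/S$. Both bounds follow from
\[
f=c'S+S\int_1^y\tilde S\,Hf\,\rho\,d\rho-\tilde S\int_0^yS\,Hf\,\rho\,d\rho ,
\]
where $c'$ is estimated by pairing with $Z$.
\end{proof}

By \eqref{K}, the operator $\cR$ is defined on all bounded functions. The next lemma is proved in Appendix A.

\begin{lemma}[Liouville property]\label{lem:Liou}
Let $f(\tau,y)$ be defined for $\tau\ge0$, $y>0$, with $|\p_\tau^jf|\lesssim_j\jy$ for all $j$. If $f=\cR[2S^2f]$, then $f$ is a constant multiple of $S$.
\end{lemma}

\section{The trapped solutions}

Fix $\ell\ge1$ and set
\[
\delta=\frac1{8(\ell+2)},\qquad m=32(\ell+3),\qquad \sigma=m+\frac12 .
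\]
The small constant $\eta=\eta(\ell)$ is chosen in Proposition \ref{prop:reg}.

\subsection{Setting}
Let $0<t_*<1$. A \emph{scale} is a locally Lipschitz function $\mu>0$ on $(0,t_*]$ with
\begin{equation}\label{scale}
\tfrac12\le t\mu'/\mu\le\ell+\tfrac12,\qquad \mu\le\eta^2t .
\end{equation}
A scale given only on $[t_1,t_*]$ is extended proportionally to $t$. We write
\[
b=\mu/t,\qquad B=\log(1/b),\qquad y=r/\mu(t),
\]
so that $y\le1/b$ in the cone.

To act on the unstable modes, we use an external force. For $t_0\le t_*/16$ and $\ba=(a_0,\dots,a_{\ell-1})\in\mathbb C^\ell$ with $|\ba|\le1$, let
\[
\psi=\mu(t_0)\chi\Big(\frac t{t_0}\Big)\sum_{j<\ell}a_j\Big(\frac t{t_0}\Big)^j,\quad \varphi=-B(t_0)\psi'',\quad \mathsf f=\sum_{k=0}^\ell\frac{r^{2k+1}\varphi^{(2k)}(t)}{4^kk!(k+1)!},
\]
and consider, with $N(u)=u-\sin u\cos u$,
\begin{equation}\label{forced}
\Box u=r^{-2}N(u)+\Box\mathsf f .
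\end{equation}
For $\ba=0$ this is \eqref{wm}. The force $\Box\mathsf f$ is a constant multiple of $r^{2\ell+1}\varphi^{(2\ell+2)}$. It is therefore supported in $t_0\le t\le2t_0$, and in the cone
\begin{equation}\label{force}
\mu^2|t^j\p_t^j\Box\mathsf f|\lesssim_j b^3B(by)^3\lesssim b^4y^{1+\delta/2}.
\end{equation}
We will see that its effect is to add $\psi$ to the scale of the bubble.

We consider \emph{complex} solutions of \eqref{forced} on $\{t_1\le t\le t_*,\ r\le t\}$, where $0<t_1\le t_*/8$. The function $u/r$ solves a radial semilinear wave equation on $\mathbb R^{1+4}$ with an entire nonlinearity. We take its data $\bd$ at $t=t_*$ in the complex radial space $\mathcal D=H^{3m+1}\times H^{3m}$ of the ball of radius $t_*$. By the standard local theory, the solution depends holomorphically on $(\bd,\ba)$ and continues as long as $u/r$ is bounded.

Let $M$ bound $1/t_*$ and the $C^{2m}$ norm of $u/r$ on the part $t\ge t_*/8$ of the cone. Constants $C_M$ depend on $M,\ell,\eta$, but not on $t_0,t_1,\ba$.

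\begin{definition}
The solution is \emph{trapped} on $[t_1,t_*]$, with scale $\mu$, if on this time interval
\begin{gather}
|u-Q(y)|\le\eta\jy^{-\delta}\quad\text{for }r\le t,\label{T1}\\
\Big|\frac2{\mu(t)\,\p_ru(t,0)}-1\Big|\le\frac12 .\label{T2}
\end{gather}
\end{definition}

\subsection{Equation for the error}
Let $u=Q_{\lambda(t)}+g$, where $|\lambda/\mu-1|\le\frac12$. Then
\begin{gather}
\Box g=\frac{2\lambda''}r+\frac G{r^2}+\Box\mathsf f,\label{eqg}\\
G=-\p_t(\lambda\lambda'S_\lambda)+N(g)+S_\lambda^2\sin2g+\sin2Q_\lambda\,\sin^2g .\label{G}
\end{gather}
With $\tc=\chi(4t/t_*)$, Duhamel's formula reads
\begin{equation}\label{duh}
\tc g=g_0+\mathsf f+\cP(\tc\lambda'')+\cR(\tc G).
\end{equation}
Here $g_0$ is generated by the source $2\tc'g_t+\tc''g$. For each $\lambda$ used below, $g/r$ is bounded in $C^{2m}$ by $C_M$ on the support of this source. Extending the source across the cone and using energy estimates on $\mathbb R^{1+4}$, we get $\|g_0/r\|_{C^{m+4}}\le C_M$.

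\subsection{Regularity}
\begin{proposition}\label{prop:reg}
There is $\eta=\eta(\ell)>0$, which can be taken arbitrarily small, with the following property. Every solution satisfying \eqref{T1} has a decomposition $u=Q_\lambda+g$ with $|\lambda/\mu-1|\lesssim\eta$ and
\begin{equation}\label{symb}
|t^j\p_t^j\lambda|\le C_M\mu,\qquad |t^j\p_t^jg|\le C_Mb^2y\jy^\delta
\end{equation}
for $0\le j\le m-2$, $t_1\le t\le t_*/2$ and $r\le t$.
\end{proposition}

\begin{proof}
Implicit constants in this proof depend only on $\ell$.

\textbf{Step 1:} \emph{Decomposition and norms.} Mollify $\log\mu$ in the variable $\log t$ at width $\eta$. This changes $\mu$ by a factor $1+O(\eta)$ and gives
\begin{equation}\label{moll}
|(\eta t\p_t)^j\log\mu|\lesssim_j\eta\qquad(j\ge1).
\end{equation}
The implicit function theorem defines $\lambda(t)\in\mathbb C$ by
\begin{equation}\label{orth}
\int g(t,r)Z(r/\mu(t))\frac{dr}r=0,
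\end{equation}
with $|\lambda/\mu-1|\lesssim\eta$ and $|g|\lesssim\eta\jy^{-\delta}$.

For a function of time on $I=[t,(1+\eta)t]$, let $\|f\|_0=\sup|f|$ and $\|f\|_a=[f]_a+|I|^{-a}\|f\|_0$, where $[f]_a$ is the homogeneous $C^a$ seminorm. The usual interpolation, product and composition inequalities hold with constants independent of $I$. Put $w=\mu t^{-\sigma-2}$ and
\[
X=\sup_{t_1\le t\le t_*/2}\frac1w\Big[\|\lambda\|_{\sigma+2}+\mu\|\lambda\|_{\sigma+3}+\sup_{r\le t}\jy^{-\delta}\Big(\frac{\|g\|_\sigma}{r+\mu}+\|g\|_{\sigma+1}\Big)\Big],
\]
where the norms of $g$ are taken at fixed $r$. This is finite, and the times $t\ge t_*/8$ contribute at most $C_M$.

We claim that $X\le C_M$ if $\eta$ is small. Otherwise there is a sequence of solutions along which $\eta\to0$ and $X$ exceeds any prescribed function of $(\eta,M)$. In Steps 2--5, $o(1)$ refers to this sequence. We may assume that each of the finitely many constants $C_M$ below is $o(X^\theta)$ for every $\theta>0$.

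\textbf{Step 2:} \emph{Nonlinear terms.} Fix $t\le t_*/4$ and use units in which $\mu(t)=1$. Write $\nu=\lambda-1$ and $Xw=\beta^{\sigma+2}$, so that $\beta=X^{1/(\sigma+2)}b$. Interpolation gives
\begin{equation}\label{nu}
\|\nu\|_a\lesssim\eta^{1-\frac a{\sigma+2}}\beta^a\qquad(0\le a\le\sigma+2).
\end{equation}
Let $\Phi=N(g)+(S_\lambda^2\sin2g-2S^2g)+\sin2Q_\lambda\sin^2g$. Then
\begin{equation}\label{ell}
y^2Hg=y^2(\Box\mathsf f-u_{tt})+\Phi,\qquad|\Phi|\lesssim\eta|g| .
\end{equation}
If $\beta\le1$, then $|u_{tt}|\lesssim\|\nu\|_2+\|g\|_0^{1-2/\sigma}\|g\|_\sigma^{2/\sigma}\lesssim\beta^2$, because $\delta(\sigma-2)\ge4$. Apply Lemma \ref{lem:H} with $\omega=\jy^2$ at each time of $I$, using \eqref{force} and \eqref{orth}. We obtain
\begin{equation}\label{g0}
\|g\|_0\lesssim\min(1,\beta^2\jy^2)\le\beta\jy .
\end{equation}
For $\beta\ge1$ this bound is trivial.

Let $a\in\{\sigma,\sigma+1\}$. The product and composition inequalities give
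\[
\|\Phi\|_a\lesssim\eta\jy^{-2\delta}\|g\|_a+\jy^{-1-\delta}\|g\|_0\|\nu\|_a .
\]
Also, $\p_t(\lambda\lambda'S_\lambda)-S\lambda''$ is the second time derivative of a holomorphic function of $\nu$ of size $O(|\nu|^2\jy^{-1})$. Its norm $\|\cdot\|_a$ is thus $O(\eta\jy^{-1}\|\nu\|_{a+2})$. With \eqref{nu} and \eqref{g0}, we conclude that
\begin{equation}\label{lin}
\|G-2S^2g+S\lambda''\|_a\le o(1)\,Xw\,\jy^{\sigma+1-a-\delta}.
\end{equation}
Put $D_h=\Delta_h\p_t^m$, for $0<h\le\eta t$. In the original units, with $S=S(y)$, this gives
\begin{equation}\label{DG}
\begin{aligned}
|D_hG-2S^2D_hg+\mu SD_h\lambda''|_*&\le o(1)\,Xw\jy^{-\delta},\\
|D_hG|_*&\lesssim\big(\min(y,1)+o(1)\big)Xw\jy^{-\delta}.
\end{aligned}
\end{equation}
Here a time derivative falling on $\mu$ or $S(y)$ gains a factor $b=o(1)$.

\textbf{Step 3:} \emph{Long increments and large $y$.} Let $t\le t_*/8$. Set $\alpha=\tc\lambda''-\psi''$ and $g_1=g_0+\mathsf f+\cP\psi''$, so that
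\begin{equation}\label{Dg}
D_hg=D_hg_1+\cP D_h\alpha+\cR D_h(\tc G).
\end{equation}
For $m\le j\le m+2$, Lemma \ref{lem:P}(ii) shows that the leading terms of $r^{-1}\p_t^j(\mathsf f+\cP\psi'')$ combine into
\[
\psi^{(j+2)}\big(\log(t_0/r)-B(t_0)\big)=-\psi^{(j+2)}\log(r/\mu(t_0)).
\]
The other terms are $O(\mu t^{-j-2}(1+Bb^2y^2))$, and $Bb^2y^2\lesssim\log(2+y)$. Hence $|D_hg_1|_*\le C_Mw\log(2+y)$.

By \eqref{scale}, the weights $w\mu\jy^{1-\delta}$ and $w\jy^{-\delta}$ decrease in $t$ at fixed $r$. So \eqref{DG} and Lemma \ref{lem:K} give $|\cR D_h(\tc G)|_*\lesssim Xw$. The $C^{1/2}$ seminorm of $\p_t^m\alpha$ on $[t,\infty)$ is $O(Xw)$; for increments longer than $\eta s$ based at a time $s$, use $|\p_t^m\alpha(s)|\lesssim Xw(s)(\eta s)^{1/2}$. Now apply Lemma \ref{lem:P}(i) in \eqref{Dg}, first at $r=\mu$ and then at every $r$. This gives successively
\begin{equation}\label{logs}
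|D_h\alpha|\log_+(h/\mu)\lesssim Xw,\qquad |D_hg|_*\lesssim Xw\log(2+y).
\end{equation}

\textbf{Step 4:} \emph{The undifferentiated terms in $X$ are $o(X)$.} This is clear for $\lambda$. For $g$, we claim that for even $j\le m$,
\begin{equation}\label{desc}
|t^j\p_t^jg|\le C_MXb^2\jy^{1+\delta/2}.
\end{equation}
For $j=m$, sum the second bound of \eqref{logs} over the times $(1+\eta)^it$. For smaller $j$, in the units of Step 2,
\[
y^2H\p_t^jg=-y^2\p_t^{j+2}g+2y\lambda^{(j+2)}+\p_t^jG-2S^2\p_t^jg+y^2\p_t^j\Box\mathsf f .
\]
The last four terms, and $(\p_t^jg,Z)$, are $O(Xb^{2+j}\jy^{1+\delta/2})$ by the definition of $X$, \eqref{lin} and \eqref{force}. Since $y\le1/b$, Lemma \ref{lem:H} passes from $j+2$ to $j$.

Take the geometric mean of \eqref{desc} for $j=0$ and the bound $|g|\lesssim\beta^2\jy^2$, with weight $\delta/2$ on the latter. We find $|g|\le C_MX^{1-\theta}b^2\jy^{1+\delta}$ for some $\theta>0$. This proves the assertion of the step.

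Consequently there are $t\le t_*/8$, $h\le\eta t$ and $r\le t$ with
\begin{equation}\label{point}
|D_h\lambda''|+\mu|\p_tD_h\lambda''|+\jy^{-\delta}|D_hg|_*\gtrsim Xw .
\end{equation}

\textbf{Step 5:} \emph{Compactness.} Use the units of Step 2 at this time $t$. For $\zeta$ in a bounded subset of $C_c^\infty((\frac12,4))$, we have $\|(g,\zeta)\|_a\lesssim Xw$ for $a=\sigma,\sigma+1$. By \eqref{eqg} and \eqref{lin}, this also holds for $a=\sigma+3$. By \eqref{orth}, $(g(t'),Z)=(g(t'),Z-Z(\cdot/\mu(t')))$ for $t'\in I$. So \eqref{moll} and the Leibniz rule give
\begin{equation}\label{mom}
\|(g,Z)\|_\sigma+\|(g,Z)\|_{\sigma+3}\lesssim\eta Xw .
\end{equation}
Since $2/y-S/y^2=S$, equation \eqref{eqg} can be written as
\begin{equation}\label{eqH}
g_{tt}+Hg=\lambda''S+y^{-2}(G-2S^2g+S\lambda'')+\Box\mathsf f .
\end{equation}
Applying $\p_tD_h$ and pairing with $Z$ yields
\begin{equation}\label{third}
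|\p_tD_h\lambda''|\lesssim\sup_{1\le y\le2}|\p_tD_hg|+o(Xw).
\end{equation}

Let $\mathsf g_n,\mathsf G_n,\alpha_n$ denote $D_hg$, $D_h(\tc G)$, $D_h\alpha$ at time $t+\tau$, $\tau\ge0$, divided by $Xw(t)$ and extended by zero outside the cone. Along a subsequence, $\alpha_n\to\alpha_\infty$ locally uniformly, and $\mathsf g_n\to\mathsf g$ weakly-$*$ on bounded sets. The function $\alpha_\infty$ is bounded and Lipschitz, $|\mathsf g|\lesssim\jy^{1+\delta}$, and $|\mathsf g_\tau|\lesssim\jy^\delta$. By \eqref{DG}, \eqref{Dg}, \eqref{mom} and \eqref{eqH},
\[
\mathsf g_\tau=\cP'\alpha_\infty+\cR[2S^2\mathsf g_\tau-S\alpha_\infty'],\qquad \mathsf g_{\tau\tau}+H\mathsf g=\alpha_\infty S,\qquad(\mathsf g,Z)=0 .
\]
The kernel of $\cR$ depends continuously on $(\tau,y)$ in $L^1(ds\,d\rho/\rho)$, since it changes by translations and dilations. Thus $\p_\tau\mathsf g_n\to\mathsf g_\tau$ locally uniformly on $\{\tau\ge0,\ y>0\}$.

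Mollify the limits in $\tau$. For $\gamma(\tau)$ with all derivatives bounded, we have $\gamma S=\cP'\gamma'+\cR[2S^3\gamma-S\gamma'']$. This follows by applying $\Box$ if $\gamma$ vanishes for large $\tau$, and by dominated convergence in general. Hence $f=\mathsf g_{\tau\tau}-\alpha_\infty S$ satisfies $f=\cR[2S^2f]$. By Lemma \ref{lem:Liou}, $\mathsf g_{\tau\tau}=(\alpha_\infty+c')S$ with $c'$ constant. Orthogonality gives $\alpha_\infty=-c'$ and $\mathsf g_{\tau\tau}=0$. Since $\mathsf g$ is bounded in $\tau$, we get $\mathsf g_\tau=0$. These conclusions pass to the unmollified limits.

The constant $\alpha_\infty$ is zero. If $h\to\infty$, this follows from \eqref{logs}. If $h$ stays bounded, the H\"older bound on $\p_t^m\alpha$ gives $|\int_0^{A}\alpha_n\,d\tau|\lesssim(hA)^{1/2}$ for every $A$, which also forces $\alpha_\infty=0$. Therefore $H\mathsf g=0$, and $\mathsf g=0$ by Lemma \ref{lem:H}.

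By \eqref{eqH}, the averages $\int_0^1\mathsf g_n\,d\tau$ are locally bounded in $C^2$ on $y>0$. It follows that $|\mathsf g_n|_*(0,y)\to0$ locally uniformly on $y>0$. For $y\le1$, we have $|\mathsf g_n|_*(0,y)\lesssim y^{1/2}+o(1)$. For the $\cR$ term in \eqref{Dg}, this follows from the second line of \eqref{DG} and the proof of Lemma \ref{lem:K}. For the $\cP$ term, it follows from Lemma \ref{lem:P}(i), \eqref{logs}, and \eqref{dP} applied to the bounded Lipschitz functions $\alpha_n$. For large $y$ we use \eqref{logs}. Altogether,
\[
\alpha_n(0)\to0,\qquad\sup_y\,\jy^{-\delta}|\mathsf g_n|_*(0,y)\to0 .
\]
With \eqref{third}, this contradicts \eqref{point}. Hence $X\le C_M$.

\textbf{Step 6:} \emph{Vanishing at the origin.} It remains to gain the factor $y$ in \eqref{symb} for $y\le2$. Differentiate \eqref{ell} $j\le m-2$ times. We have $|t^j\p_t^ju_{tt}|\le C_Mb^2$ and
\[
|t^j\p_t^j\Phi|\le C\eta|t^j\p_t^jg|+C_M\sum_{i<j}|t^i\p_t^ig| .
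\]
Lemma \ref{lem:H} with $a=\frac12$ and induction on $j$ give $|t^j\p_t^jg|\le C_Mb^2y^{1/2}$. Then $|t^j\p_t^j\Phi|\le C_Mb^2y^{3/2}$, and the last part of Lemma \ref{lem:H} applies.
\end{proof}

\subsection{Modulation equations}
For the rest of this section $u$ is trapped, and implicit constants may depend on $M$. We redefine
\begin{equation}\label{lam}
\lambda(t)=\frac2{\p_ru(t,0)},\qquad g=u-Q_\lambda .
\end{equation}
By \eqref{symb} and \eqref{T2}, the ratio of the new $\lambda$ to the old one is $1+O(b^2)$, also after applying $t^j\p_t^j$ to the error. So \eqref{symb} remains valid, and now $\p_rg(t,0)=0$. In particular,
\begin{equation}\label{cont}
\jy^\delta|u-Q(y)|\le C|\lambda/\mu-1|+C_Mb^{1/2},\qquad|u/r|\le C_M/\mu .
\end{equation}
Thus \emph{a trapped solution continues, and stays trapped, as long as $|\lambda/\mu-1|\ll\eta$ and $b$ is small in terms of $M$.}

For $t\le t_*/4$, define
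\[
E=\lambda''\Big(\log\frac\lambda2+\frac12\Big)+\frac{\lambda'^2}{2\lambda}+\int_t^\infty(\tc\lambda'')'(s)\log(s-t)\,ds .
\]

\begin{proposition}[The law of the scale]\label{prop:law}
For $\ell-1\le j\le\ell+1$,
\begin{equation}\label{law}
|\p_t^j(E-\varphi)|\lesssim b^{\delta/2}\mu\,t^{-j-2}.
\end{equation}
\end{proposition}

\begin{proof}
For $j\ge\ell-1$, the right side of \eqref{law} has logarithmic derivative at most $-\frac7{16t}$. It is therefore bounded below, and we can lower $j$ by integrating from $t_*/4$. So it suffices to prove \eqref{law} for $j=n:=m-6$. We compute $\p_t^n(g/r)$ in two ways, at fixed $r$, and compare at $y=b^{-1/2}$.

The equation for $g$ can be written as
\begin{gather*}
\frac1{rS_\lambda}\p_r\Big(rS_\lambda^2\,\p_r\frac g{S_\lambda}\Big)=\p_t^2Q_\lambda+R,\\
R=g_{tt}-\Box\mathsf f-r^{-2}\big(N(g)+S_\lambda^2(\sin2g-2g)+\sin2Q_\lambda\sin^2g\big).
\end{gather*}
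By \eqref{symb} and \eqref{force}, $\mu^2|t^j\p_t^jR|\lesssim b^4y\jy$ for $j\le n$. For $y\ge2$, explicit integration gives
\[
\frac1{2\lambda}\int_0^rS_\lambda\,\p_t^2Q_\lambda\,\rho\,d\rho=\lambda''\Big(1-2\log\frac r\lambda\Big)+\frac{\lambda'^2}\lambda+O(\mu t^{-2}y^{-2}).
\]
Integrating once more, and using $\p_rg(t,0)=0$, we find
\[
\frac gr=\lambda''\Big(1-\log\frac r\lambda\Big)+\frac{\lambda'^2}{2\lambda}+O\big(\mu t^{-2}(y^{-1}+b^2y^3)\big).
\]
Each of the first $n$ time derivatives of the error costs a factor $t^{-1}$.

On the other hand, \eqref{G} and \eqref{symb} give $|t^j\p_t^jG|\lesssim b^2$ for $j\le n+1$. Hence $|\p_t^nG|_*\lesssim\mu t^{-n-2}\jy^{-1}$. Apply Lemmas \ref{lem:K} and \ref{lem:P}(ii) in \eqref{duh}. At $y=b^{-1/2}$,
\[
\p_t^n\frac gr=\p_t^n\Big[\varphi+\lambda''\Big(\log\frac2r+\frac12\Big)-\int_t^\infty(\tc\lambda'')'(s)\log(s-t)\,ds\Big]+O(b^{\delta/2}\mu t^{-n-2}).
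\]
Subtracting the two expansions cancels $\log r$ and gives \eqref{law}.
\end{proof}

The $j$-th derivative of the integral in $E$ equals $-\lambda^{(j+2)}\log t+J_j$, where
\[
J_j=\int_t^\infty(\tc\lambda'')^{(j+1)}(s)\log\frac{s-t}t\,ds .
\]
For $\ell-1\le j\le\ell+1$, \eqref{scale} and \eqref{symb} give $J_j=O(\mu t^{-j-2})$. Thus $E^{(j)}=-B\lambda^{(j+2)}+O(\mu t^{-j-2})$, and \eqref{law} implies
\begin{equation}\label{high}
|t^j\p_t^j(\lambda-\psi)|\lesssim\mu/B,\qquad\ell+1\le j\le\ell+3 .
\end{equation}

We define the \emph{modes} $z_0,\dots,z_\ell$ of $\lambda$ by the polynomial identity
\[
\sum_{i=0}^\ell\frac{\lambda^{(i)}(t)}{i!}(x-t)^i=\sum_{j=0}^\ell z_j(t)\Big(\frac xt\Big)^j .
\]
Then $\lambda=\sum z_j$, $t\lambda'=\sum jz_j$ and $z_\ell=t^\ell\lambda^{(\ell)}/\ell!$. The $t$-derivative of the left side is $\lambda^{(\ell+1)}(x-t)^\ell/\ell!$. So \eqref{high} gives, for $t\le t_0$,
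\begin{equation}\label{modes}
tz_j'=jz_j+O(\mu/B),\qquad0\le j\le\ell .
\end{equation}
The modes of $\lambda-\psi$ satisfy \eqref{modes} for all $t\le t_*/4$.

\subsection{Improved modulation equation}
The error in \eqref{modes} is too large to control the neutral mode $z_\ell$, so we return to \eqref{law}. Set
\[
U=(z_0,\dots,z_{\ell-1})/\mu,\qquad V=z_\ell/\mu .
\]

\begin{lemma}\label{lem:neutral}
Fix a scale with $B\to\infty$ and $t\mu'/\mu=\ell+O(1/B)$ as $t\to0$; constants may depend on it. Let $t_0$ be small. On $[t_1,t_0]$,
\begin{equation}\label{U}
\frac{dU_j}{dL}=(\ell-j)U_j+O\Big(\frac1B\Big),\qquad|U|\lesssim\frac{t_1}t+\frac1B .
\end{equation}
If moreover $|V-1|\le\frac12$ on $[t_1,t_0]$, then the following hold.
\begin{enumerate}
\item[(i)] If $\ell\ge2$ and $t_1\le t\le t'\le t_0$, then, with $L'=\log(1/t')$,
\[
\frac{z_\ell}{\mu_\ell}(t)=\frac{z_\ell}{\mu_\ell}(t')\Big(1+O\Big(\frac{\log L'}{L'}\Big)\Big).
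\]
\item[(ii)] If $\ell=1$, then $P=\log(2/\lambda')-1$ satisfies
\[
\frac d{dL}P^2=1+O(\varrho),\qquad\varrho=B^{-2}+(t_1/t)^{1/4}+(t/t_0)^{1/4}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The equation in \eqref{U} is \eqref{modes}. To get the bound, integrate it from $t_1$, using that $U(t_1)=O(1)$ and that $B$ is Lipschitz in $L$.

(i) Let $A=-E^{(\ell-2)}-\int_t^\infty(\tc\lambda'')^{(\ell-2)}\frac{ds}s$. In $E^{(\ell-2)}$, write $\log(s-t)=\log s+\log(1-t/s)$ and integrate the first part by parts. Together with \eqref{law}, this gives
\[
A=B\lambda^{(\ell)}+O(\mu t^{-\ell}),\qquad tA'=\lambda^{(\ell)}+O(b^{\delta/2}\mu t^{-\ell}).
\]
We have $|\lambda^{(\ell)}|\gtrsim\mu t^{-\ell}$ and $B=(\ell-1)L+O(\log L)$. Therefore
\[
\frac d{dL}\log A=-\frac1{(\ell-1)L}+O\Big(\frac{\log L}{L^2}\Big).
\]
Integration gives (i), since $z_\ell/\mu_\ell=\lambda^{(\ell)}L^{\ell/(\ell-1)}/\ell!$.

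(ii) We have $|\lambda'|\simeq b$ and, by \eqref{U}, $t\lambda'/\lambda=1+O(B^{-1}+\varrho)$. By \eqref{high} for $s\le t_0$ and \eqref{symb} for $s\ge t_0$, we have $t^2J_1=O(b(B^{-1}+\varrho))$. So \eqref{law} with $j=1$ gives
\[
t^2\lambda'''=-\frac{\lambda'}{2B}+O(b\varrho).
\]
Recall that $|t\lambda''|\lesssim b/B$ and $|tb'/b|\le\frac12$. It follows that for all $s\ge t$,
\[
s^2(\tc\lambda'')'(s)=-\frac{\lambda'(t)}{2B(t)}+O\big(b(t)\varrho(t)(s/t)^{4/5}\big).
\]
Since $\int_1^\infty x^{-2}\log(x-1)\,dx=0$, we get $tJ_0=O(b\varrho)$. Now \eqref{law} with $j=0$ reads
\begin{equation}\label{one}
\frac{t\lambda''}{\lambda'}\Big(\log\frac{2t}\lambda-\frac12\Big)=\frac{t\lambda'}{2\lambda}+O(\varrho).
\end{equation}
In particular $P_L=t\lambda''/\lambda'=\frac1{2B}+O(\varrho)$. Integrating $(t\lambda'-\lambda)'=t\lambda''$ from $t_1$ then gives
\[
t\lambda'/\lambda=1+\tfrac1{2B}+O(\varrho)=1+P_L+O(\varrho).
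\]
So \eqref{one} becomes $P_L(P+\frac12)=\frac12+\frac12P_L+O(\varrho)$, which is (ii).
\end{proof}

For a solution trapped on all of $(0,t_*]$, the lemma holds with $t_1=0$.

\section{Proof of the main theorems}

Fix $\bs u_0\in\cM_\ell$, with blow-up time $T$ and constant $c$. Let $u^0$ be its solution, and put $\mu=c\mu_\ell$. For small $t_*$, this is a scale as in Lemma \ref{lem:neutral}.

\subsection{Entering the trapped regime}
\begin{lemma}\label{lem:enter}
As $t\to0$, we have $\sup_{r\le t}\jy^\delta|u^0-Q(y)|\to0$ and $\mu(t)\p_ru^0(t,0)\to2$.
\end{lemma}

\begin{proof}
Use \eqref{duh} with $\lambda=\mu$ and $\ba=0$. By \eqref{unif}, we can choose $t_*$ so that $|g|\le\theta$ in the cone, with $\theta$ small. Let $\omega=\jy^{-2\delta}$. The total source satisfies
\[
|2r\mu''+G|\lesssim b+S^2+\theta^2|g|\lesssim\omega+\theta^2|g| .
\]
By \eqref{scale}, $\omega(t+s,\rho)\le(1+s/t)^{2(\ell+1)\delta}\kappa^{-2\delta}\omega(t,r)$. Since $r\le t$ and $2(\ell+2)\delta=\frac14$, the bounds \eqref{K} give
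\[
\iint|K|\,\omega(t+s,\rho)\,ds\,\frac{d\rho}\rho\lesssim\omega(t,r)\int\kappa^{1/4}\frac{d\rho}\rho\lesssim\omega(t,r),
\]
with constants depending only on $\ell$. Also $|g_0|\le Ct\le C'\omega$. Take the supremum of $|g|/\omega$ over $t\ge t_1$ and absorb the term with $\theta^2$. This gives $|g|\le C''\omega$, uniformly in $t_1$.

Hence $\jy^\delta|g|\le(C''|g|)^{1/2}$, which tends to zero by \eqref{unif}. In particular \eqref{T1} holds for small $t$, and the second limit follows from \eqref{symb}.
\end{proof}

We fix $t_*$ so that $u^0$ satisfies \eqref{T1} and \eqref{T2} on $(0,t_*]$ with the right sides halved. Let $\bd_0\in\mathcal D$ be its data at $t_*$, and fix a bound $M$ valid for all data near $\bd_0$. By \eqref{U}, the solution $u^0$ has $U\to0$ and $V\to1$.

\subsection{Control of the unstable modes}
We choose $\epsilon\ll\eta$, then a small $t_0$, and then a small ball $\mathcal O\subset\mathcal D$ centered at $\bd_0$. Let $\mathbb B=\{x\in\mathbb C^\ell:|x|<\epsilon\}$. For $\bd\in\mathcal O$ and $0<\tau\le t_0$, let $\Omega_\tau$ be the set of $|\ba|<2\epsilon$ for which the solution of \eqref{forced} is trapped on $[\tau,t_*]$ and has $|U|<\epsilon$ on $[\tau,t_0]$.

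\begin{proposition}\label{prop:shoot}
\textup{(i)} The map $\ba\mapsto U(\tau)$ is a biholomorphism from $\Omega_\tau$ onto $\mathbb B$. As $\tau\to0$, its inverse $\ba_\tau(x,\bd)$ converges uniformly on $\mathbb B\times\mathcal O$ to a holomorphic function $\ba_*(\bd)$. These maps are real for real arguments.

\textup{(ii)} For $|\ba|<2\epsilon$, the solution is trapped on $(0,t_*]$ if and only if $\ba=\ba_*(\bd)$. In that case $\lambda/\mu$ converges as $t\to0$, uniformly in $\bd$, to a holomorphic function $V_*(\bd)$ close to $1$. If $\ell=1$, then $V_*=1$.
\end{proposition}

\begin{proof}
Here $o(1)$ denotes quantities that can be made arbitrarily small by the choice of $t_0$ and $\mathcal O$.

\textbf{Step 1:} \emph{Effect of the force.} By continuous dependence, the solution is trapped on $[2t_0,t_*]$, with $U=o(1)$ and $V=1+o(1)$ at $2t_0$. On $[t_0,2t_0]$, the modes of $\lambda-\psi$ obey \eqref{modes}. After division by $\mu$, they stay equal to $(0,\dots,0,1)+o(1)$. So $|\lambda/\mu-1|\le C(\ell)\epsilon$, and the solution stays trapped by \eqref{cont}. The modes of $\psi$ at $t_0$ are $\mu(t_0)(\ba,0)$. Hence, for $|\ba|\le2\epsilon$,
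\begin{equation}\label{start}
U(t_0)=\ba+o(1),\qquad V(t_0)=1+o(1).
\end{equation}

\textbf{Step 2:} \emph{The neutral mode.} Let $t\le t_0$. While the solution is trapped and $|V-1|\le\frac12$, Lemma \ref{lem:neutral} improves this bound to $V=1+o(1)$. For $\ell\ge2$ this is immediate. For $\ell=1$, we have $V=e^{\sqrt L-P}$ and $B=\sqrt L+O(1)$. With $L_0=\log(1/t_0)$, integration of Lemma \ref{lem:neutral}(ii) gives
\begin{equation}\label{P}
|P-\sqrt L|\lesssim\frac{o(1)\sqrt{L_0}+1+\log(L/L_0)}{\sqrt L}=o(1).
\end{equation}
By \eqref{cont}, the solution therefore stays trapped as long as $|U|\le\epsilon$.

\textbf{Step 3:} \emph{Degree.} By Step 2, $\Omega_\tau$ is open. By \eqref{start}, it is relatively compact in $\{|\ba|<2\epsilon\}$. By the second bound in \eqref{cont}, a limit of parameters in $\Omega_\tau$ gives a solution trapped on $[\tau,t_*]$, with $|U|\le\epsilon$ on $[\tau,t_0]$. By \eqref{U},
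\[
\frac d{dL}|U|^2\ge2|U|^2-\frac{C|U|}B>0\qquad\text{when }|U|=\epsilon .
\]
So equality $|U|=\epsilon$ can occur only at $t=\tau$. Hence $U(\tau):\Omega_\tau\to\mathbb B$ is proper, and this holds jointly for $\tau$ in compact intervals. Its degree is then independent of $\tau$, and equals $1$ by \eqref{start}.

A proper holomorphic map between open subsets of $\mathbb C^\ell$ has finite fibers, and each point of a fiber contributes at least $1$ to the degree. So our map is bijective, hence biholomorphic. By the implicit function theorem, $\ba_\tau$ is holomorphic in $(x,\bd)$. It commutes with complex conjugation by uniqueness.

\textbf{Step 4:} \emph{The limit.} Let $\tau'\le\tau^2$ and $\ba\in\Omega_{\tau'}$. Then $\ba=\ba_\tau(U(\tau),\bd)$, and $|U(\tau)|\lesssim1/B(\tau)$ by \eqref{U}. Since $|\ba_\tau|<2\epsilon$ on $\mathbb B$, the Schwarz lemma gives
\begin{equation}\label{schwarz}
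|\ba-\ba_\tau(0,\bd)|\lesssim1/B(\tau).
\end{equation}
This proves the uniform convergence in (i). The limit $\ba_*(\bd)$ lies in the closure of every $\Omega_\tau$, so its solution is trapped on $(0,t_*]$.

Conversely, a solution trapped on $(0,t_*]$ has $|U|\le C/B<\epsilon$ on $(0,t_0]$. Its parameter belongs to every $\Omega_\tau$, and equals $\ba_*(\bd)$ by \eqref{schwarz}. The uniform convergence of $\lambda/\mu=V+O(1/B)$ follows from Lemma \ref{lem:neutral}(i) or from \eqref{P}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Part (iii) follows from Lemma \ref{lem:neutral} applied to $u^0$.

For $(\bs v_0,T')$ near $(\bs u_0,T)$, let $\bd(\bs v_0,T')\in\mathcal D$ be the state on $r\le t_*$, at physical time $T'-t_*$, of the wave map with data $\bs v_0$. This is a smooth map. Define
\[
\mathbf A(\bs v_0,T')=\ba_*(\bd(\bs v_0,T'))\in\mathbb R^\ell .
\]
Then $\mathbf A(\bs u_0,T)=0$. If $\mathbf A(\bs v_0,T')=0$, the wave map is trapped in the cone with tip at time $T'$. By Proposition \ref{prop:shoot}(ii) and \eqref{symb}, it satisfies \eqref{unif} with blow-up time $T'$ and constant $cV_*$. So $\bs v_0\in\cM_\ell$.

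\textbf{Step 1:} \emph{$D_{\bs v_0}\mathbf A$ is onto.} For small real $\ba$, use the force $\chi(r/t_*)\Box\mathsf f$ on the whole space. Take the solution equal to $u^0$ for $t\le t_0$, and solve back to the initial time. Its data $\bs v_0(\ba)\in\cX$ depend smoothly on $\ba$, and $\bs v_0(0)=\bs u_0$. This forced solution is trapped on $(0,t_*]$. By uniqueness, $\mathbf A(\bs v_0(\ba),T)=\ba$.

\textbf{Step 2:} \emph{$\p_{T'}\mathbf A\ne0$.} Let $\Theta_t(\ba,\bd)=\lambda(t)/\mu(t)$. The functions $\bd\mapsto\Theta_t(\ba_*(\bd),\bd)$ are holomorphic and bounded on $\mathcal O$, uniformly in $t$. By Cauchy's estimate, their derivatives at $\bd_0$ are uniformly bounded.

Suppose that $\p_{T'}\mathbf A(\bs u_0,T)=0$. By the chain rule, $\p_{T'}\Theta_t(0,\bd(\bs u_0,T'))$ at $T'=T$ is then bounded in $t$. But changing $T'$ only translates $u^0$ in time. So this derivative equals $-\lambda'(t)/\mu(t)\sim-\ell/t$, a contradiction.

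\textbf{Step 3:} \emph{The leaf.} Let $\mathbf e=\p_{T'}\mathbf A(\bs u_0,T)$. The equation $\mathbf e\cdot\mathbf A=0$ defines a smooth function $T'=T(\bs v_0)$. Put
\[
\Gamma(\bs v_0)=\mathbf A(\bs v_0,T(\bs v_0))\in\mathbf e^\perp\simeq\mathbb R^{\ell-1}.
\]
Its derivative at $\bs u_0$ is the projection of $D_{\bs v_0}\mathbf A$ onto $\mathbf e^\perp$, which is onto by Step 1. This proves (i).

\textbf{Step 4:} \emph{Gluing.} For $n\ge3$, let $\cM_{\ell,n}$ consist of those $\bs v_0\in\cM_\ell$ whose solution $v$ has blow-up time $T'>1/n$ and satisfies
\[
|v-Q(y)|\le\tfrac\eta2\jy^{-\delta}\quad\text{for }r\le t\le1/n,\qquad y=\frac r{c'\mu_\ell(t)},
\]
where $c'$ is its constant. By Lemma \ref{lem:enter}, these sets increase to $\cM_\ell$. We give $\cM_{\ell,n}$ the separable metric topology induced by $(\bs v_0,T',c')\in\cX\times\mathbb R^2$.

If $\bs u_0\in\cM_{\ell,n}$, then its leaf contains a neighborhood of $\bs u_0$ in $\cM_{\ell,n}$. Indeed, a nearby solution satisfies \eqref{T1} and \eqref{T2} with scale $c\mu_\ell$ on all of $(0,t_*]$. For small $t$, this follows from the definition of $\cM_{\ell,n}$ and Proposition \ref{prop:reg}. For the other $t$, it follows from continuous dependence. So $\mathbf A(\bs v_0,T')=0$ by Proposition \ref{prop:shoot}(ii). By Lindel\"of's theorem, countably many leaves cover each $\cM_{\ell,n}$, and hence $\cM_\ell$.

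Finally, by \eqref{symb} and the uniform convergence in Proposition \ref{prop:shoot}(ii), every leaf lies in some $\cM_{\ell,n}$, and $T',c'$ are continuous on it. Thus any leaf containing $\bs u_0$ is, near $\bs u_0$, contained in the leaf constructed at $\bs u_0$. They have the same finite codimension, so they coincide near $\bs u_0$. This proves (ii). \qed

\subsection{Proof of Theorem \ref{thm:adj}}
It suffices to treat $k=\ell-1\ge1$. For small $\tau$ and $\xi\in\mathbb R^k$ with $|\xi|\le\epsilon$, consider the real solution with data $\bd_0$ and parameter
\[
\ba=\ba_\tau\big(\tfrac\epsilon2(\xi,1),\bd_0\big).
\]
By Proposition \ref{prop:shoot}(i), $\ba\to0$ as $\tau\to0$, uniformly in $\xi$. Put $\zeta_j=z_j/z_k$ and $\zeta=(\zeta_0,\dots,\zeta_{k-1})$. Then $\zeta(\tau)=\xi$ and $0<\zeta_\ell(\tau)<3/\epsilon$.

\textbf{Step 1:} \emph{A second bootstrap.} For $t\le\tau$, replace the scale by $\mu(\tau)\lambda(t)/\lambda(\tau)$. Fix $b_1$ small in terms of $M$ and $\epsilon$. We follow the solution as long as
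\begin{equation}\label{boot}
z_k>0,\qquad|\zeta|\le\epsilon,\qquad-\epsilon\le\zeta_\ell\le3/\epsilon,\qquad b\le b_1 .
\end{equation}
Under these bounds, $\lambda\simeq z_k$ and $k-\frac14\le t\lambda'/\lambda\le\ell+\frac14$. So the new function is a scale. Since $|\lambda/\mu-1|\le C(\ell)\epsilon$, the solution stays trapped by \eqref{cont}. By \eqref{modes},
\begin{equation}\label{zeta}
\frac{d\zeta_j}{dL}=(k-j)\zeta_j+O(1/B).
\end{equation}
Hence the conditions on $z_k$ and $\zeta_\ell$ cannot be the first to fail, and the flow is strictly outgoing at $|\zeta|=\epsilon$.

To control $b$, let $q=u_r-r^{-1}\sin u$. For $t\le t_0$ we have $r\p_t(u_t^2+q^2)=2\p_r(ru_tq)$. So the Bogomol'ny\u\i\ energy
\[
\mathcal E(t)=\int_0^t(u_t^2+q^2)\,r\,dr
\]
is nondecreasing in $t$. For $u^0$, it tends to $0$ as $t\to0$ by \eqref{defM}. Since $\ba\to0$, it follows that $\sup_{t\le\tau}\mathcal E(t)\to0$ as $\tau\to0$. For $r\le\lambda$, \eqref{symb} gives $u_t=-(\lambda'/\lambda)S_\lambda+O(b^2/t)$, whence $\mathcal E\gtrsim b^2$. Thus $b\le b_1/2$ if $\tau$ is small.

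The only possible exit from \eqref{boot} is therefore a transversal one through $|\zeta|=\epsilon$. If every $\xi$ led to an exit, the exit map would retract the ball $|\xi|\le\epsilon$ onto its boundary. So for some $\xi$, the bounds \eqref{boot} hold on $(0,\tau]$.

\textbf{Step 2:} \emph{The new rate.} Extend this solution to the whole space by starting from $\bs u_0$ with the force $\chi(r/t_*)\Box\mathsf f$. For $t\le t_0$ it is a wave map. Solving \eqref{wm} back from $t_0$ to the initial time gives data $\bs v_0\in\cX$, and $\bs v_0\to\bs u_0$ as $\tau\to0$. We show that $\bs v_0\in\cM_k$.

This wave map blows up at $t=0$, and $u(t,\lambda(t))$ stays near $\pi/2$. So $\lambda/t\to0$ by \eqref{resolution}, that is, $B\to\infty$. Bounded solutions of \eqref{zeta} satisfy $\zeta_j=O(1/B)$ as $t\to0$ for $j\ne k$. Hence $t\lambda'/\lambda=k+O(1/B)$. Also, \eqref{symb} gives $|u-Q_\lambda|\lesssim b^{1/2}\jy^{-1/4}$.

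With a smaller $t_*$, the solution is therefore trapped with $k$ in place of $\ell$, with scale $\lambda$ and no force. Lemma \ref{lem:neutral} applies, with $U\to0$ and $V\to1$. If $k\ge2$, part (i) shows that $\lambda/\mu_k$ has a positive limit. If $k=1$, then $P=B+O(1)$, and part (ii) gives $P^2=L+O(\log L)$. Thus $P-\sqrt L\to0$ and $\lambda\sim t\lambda'\sim\mu_1$. In both cases \eqref{unif} holds with index $k$. \qed

\subsection{Proof of Corollary \ref{cor}}
The sets $\cM_\ell$ are disjoint and $\cM_1$ is open. So the first statement follows from Theorem \ref{thm:adj}.

The functions $rp(r^2)e^{-r^2}$ are dense among odd Schwartz functions. Hence the data in the corollary form a dense affine subspace $\mathcal A$ of $\cX$. Given $\bs u_0\in\cM_\ell$, choose $\ell-1$ directions parallel to $\mathcal A$ on whose span $D\Gamma(\bs u_0)$ is invertible. By the implicit function theorem, a point of $\mathcal A$ close to $\bs u_0$ can be moved into $\Gamma^{-1}(0)$ by a small vector of this span. The last statement follows from Theorem \ref{thm:J}. \qed

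\appendix
\section{The Liouville property}
\begin{proof}[Proof of Lemma \ref{lem:Liou}]
We may assume that $f$ is real. By \eqref{K}, $v=y^{1/2}f$ is bounded, with all its $\tau$-derivatives. It solves
\[
v_{\tau\tau}-v_{yy}=(2S^2-\tfrac34)y^{-2}v .
\]
Replace the source $2S^2f$ by $\chi(\tau/n)2S^2f$. The resulting solutions obey the same bounds and vanish for large $\tau$. Integrating along the lines $(\tau+s,y+s)$ and letting $n\to\infty$, we obtain $|v_y-v_\tau|\lesssim1/y$.

Put $W=(\frac12+\cos Q)/y$, the logarithmic derivative of $y^{1/2}S$, and
\[
p=v_y-Wv-v_\tau,\qquad q=v_y-Wv+v_\tau .
\]
Then
\begin{equation}\label{pq}
(\p_\tau+\p_y)p=-Wq,\qquad(\p_\tau-\p_y)q=Wp .
\end{equation}
Integrating $Hf=-f_{\tau\tau}$ from the origin shows that $p,q=O(y^{3/2})$ near $y=0$. Thus $|p|\lesssim\jy^{-1}$, and $q=p+2v_\tau$ is bounded and Lipschitz.

By \eqref{pq}, $(\p_\tau+\p_y)p^2+(\p_\tau-\p_y)q^2=0$. Integration over the triangle $\tau+y\le A$ gives
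\begin{equation}\label{tri}
\int_0^A(p^2+q^2)(0,y)\,dy=2\int_0^Ap^2(A-y,y)\,dy .
\end{equation}
The right side is bounded. Hence $q(0,\cdot)\in L^2$, and $q(0,y)\to0$ as $y\to\infty$.

Let $\bar p(y)=\limsup_{\tau\to\infty}|p(\tau,y)|$, and define $\bar q$ likewise. Integrate \eqref{pq} along characteristics, from $y=\infty$ for $p$ and from $\tau=0$ for $q$. Fatou's lemma gives
\[
\bar q(y)\le\int_y^\infty|W|\,\bar p,\qquad\bar p(y)\le\int_y^\infty|W|\,\bar q .
\]
For $y\ge1$ we have $|W|\le\frac1{2y}$. So $\sup_{y\ge1}y(\bar p+\bar q)$ is finite and at most half of itself, hence zero. By Gronwall's inequality, $\bar p=\bar q=0$ for all $y>0$.

By dominated convergence, the right side of \eqref{tri} tends to $0$ as $A\to\infty$. Thus $p=q=0$ at $\tau=0$, and by translation for all $\tau\ge0$. This means that $f_\tau=0$ and $\p_y(f/S)=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Collot} C. Collot, \emph{Type II blow up manifolds for the energy supercritical semilinear wave equation}, Mem. Amer. Math. Soc. 252 (2018).
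\bibitem{CMM} R. C\^ote, Y. Martel, F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011).
\bibitem{DPW} J. D\'avila, M. del Pino, J. Wei, \emph{Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. 219 (2020).
\bibitem{DKMM} T. Duyckaerts, C. Kenig, Y. Martel, F. Merle, \emph{Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}, Comm. Math. Phys. 391 (2022).
\bibitem{HOV} J. Hubbard, R. Oberste-Vorth, \emph{H\'enon mappings in the complex domain II}, in: Real and Complex Dynamical Systems, Kluwer, 1995.
\bibitem{JL} J. Jendrej, A. Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}, J. Amer. Math. Soc. 38 (2025); arXiv:2106.10738.
\bibitem{JLR} J. Jendrej, A. Lawrie, C. Rodriguez, \emph{Dynamics of bubbling wave maps with prescribed radiation}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
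\bibitem{JXYZ} J. Jendrej, J. Xu, X. Yuan, L. Zhao, \emph{Quantized slow blowup dynamics for the energy-critical Schr\"odinger map flow}, arXiv:2610.20313.
\bibitem{Jeong} U. Jeong, \emph{Quantized slow blow-up dynamics for the energy-critical corotational wave maps problem}, arXiv:2312.16452.
\bibitem{Kim} K. Kim, \emph{Sharp universal rate for stable blow-up of corotational wave maps}, Comm. Math. Phys. 402 (2023).
\bibitem{KK} K. Kim, S. Kwon, \emph{Construction of blow-up manifolds to the equivariant self-dual Chern--Simons--Schr\"odinger equation}, arXiv:2009.02943.
\bibitem{TKim} T. Kim, \emph{Smooth radial quantized Type II blow-up for the three-dimensional energy-critical nonlinear Schr\"odinger equation}, arXiv:2610.26127.
\bibitem{KST} J. Krieger, W. Schlag, D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008).
\bibitem{Pillai} M. Pillai, \emph{Infinite time blow-up solutions to the energy critical wave maps equation}, Mem. Amer. Math. Soc. 284 (2023).
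\bibitem{RR} P. Rapha\"el, I. Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. IH\'ES 115 (2012).
\bibitem{RS} P. Rapha\"el, R. Schweyer, \emph{Quantized slow blow-up dynamics for the corotational energy-critical harmonic heat flow}, Anal. PDE 7 (2014).
\bibitem{Simon} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997).
\bibitem{Struwe} M. Struwe, \emph{Equivariant wave maps in two space dimensions}, Comm. Pure Appl. Math. 56 (2003).
\end{thebibliography}

\end{document}
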